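\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[left=2cm,right=2cm,top=3cm,bottom=3cm]{geometry}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newcommand{\vr}{\varrho}
\newcommand{\vt}{\vartheta}
\newcommand{\ep}{\varepsilon}
\newcommand{\vu}{\mathbf{u}}
\newcommand{\vw}{\mathbf{w}}
\newcommand{\se}{\mathsf{e}}
\newcommand{\D}{\,{\rm d}}
\newcommand{\Div}{{\rm div}_x}
\newcommand{\Grad}{\nabla_x}
\newcommand{\Ez}{\mathcal{E}_0}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\wt}{\widetilde}

\begin{document}

\title{\bf Existence and non--existence of entropy solutions to the Euler system of gas dynamics with finite energy data}
\author{Claude}
\date{Autonomous unpublished manuscript}
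\maketitle

\begin{abstract}
We study the solvability of the complete Euler system for data of finite energy. In one space dimension, with $1<\gamma<3$, we construct global entropy solutions for arbitrary initial density and velocity of finite energy, vacuum included, and arbitrary initial entropy of bounded variation. They satisfy the energy balance locally, in the mass coordinate. In two and three dimensions, we exhibit finite energy data for which no weak solution satisfies the Eulerian energy equation, on any time interval. The existence proof rests on:
\begin{itemize}
\item An instantaneous $L^\infty$ bound for flows with frozen entropy.
\item A subsolution that stores the energy lost by such a flow as an extra pressure.
\item Convex integration in one space dimension with unbounded laminates.
\end{itemize}
\end{abstract}

\section{Introduction}

A perfect gas in a bounded container $\Omega\subset R^d$, with density $\vr$, velocity $\vu$ and specific entropy $s$, obeys

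\medskip\noindent{\bf the conservation of mass and momentum}
\begin{equation}\label{i1}
\partial_t\vr+\Div(\vr\vu)=0,\qquad \partial_t(\vr\vu)+\Div(\vr\vu\otimes\vu)+\Grad p=0;
\end{equation}
{\bf the conservation of energy}
\begin{equation}\label{i2}
\partial_tE+\Div\big((E+p)\vu\big)=0,\qquad E=\tfrac12\vr|\vu|^2+c_vp;
\end{equation}
{\bf the entropy inequality}
\begin{equation}\label{i3}
\partial_t(\vr s)+\Div(\vr s\vu)\ge0.
\end{equation}
The gas is polytropic: $p=\vr\vt=\vr^\gamma\exp(s/c_v)$, where $\vt$ is the temperature and $c_v=1/(\gamma-1)$. The walls are impermeable, $\vu\cdot\mathbf n|_{\partial\Omega}=0$.

Feireisl \cite{Fe} constructs statistical solutions of this system out of dissipative (measure--valued) solutions. He works in that class because the existence of weak solutions for general data is an open problem. This problem is the subject of the present paper. The known results include the following.
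\begin{itemize}
\item For $d=1$, global entropy solutions exist if the total variation of the data is small, Glimm \cite{Gl}, or if its product with $\gamma-1$ is small, Liu \cite{Liu}, Temple \cite{Te}.
\item Compensated compactness handles large data for the \emph{isentropic} system, see DiPerna \cite{Di}, Lions, Perthame and Souganidis \cite{LPS}, and, for finite energy, LeFloch and Westdickenberg \cite{LW}. Lu \cite{Lu} applies it to a non--isentropic model with transported entropy. These solutions lose energy in shocks, so they do not satisfy \eqref{i2}.
\item For $d\ge2$, convex integration \cite{DS} yields global admissible solutions of the isentropic system for dense sets of data \cite{CVY,BM}. Demmel and Wiedemann \cite{DW} reach all $L^2$ data for the incompressible system, with a global energy inequality.
\item For $d=1$, convex integration has been used to prove non--uniqueness for certain systems by Chen, Vasseur and Yu \cite{CVY2} and by Krupa \cite{Kr}. For the $p$--system with its energy, Johansson and Tione \cite{JT} exclude the basic finite configurations on which the method usually relies.
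\end{itemize}

We prove two theorems. Let $d=1$ and $1<\gamma<3$. Then \emph{a global entropy solution exists for all data of finite energy whose entropy has bounded variation} (Theorem \ref{mT1}). There is no smallness hypothesis, and the initial density and velocity may be unbounded and merely measurable. The energy balance holds in the Lagrangian form customary in one dimension. If $d=2,3$, \emph{there are finite energy data for which \eqref{i1}--\eqref{i3} has no solution, even locally in time} (Theorem \ref{mT2}).

To prove existence, we first solve \eqref{i1} with the entropy of each particle frozen. As long as this flow conserves energy, it is the desired solution. Afterwards we return the lost energy to the gas by convex integration. Spending an energy deficit in this way is an idea found in \cite{CVY,DW}. Here the energy has to be returned through an integrable flux, and there is no transverse direction in which to oscillate.

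Section \ref{d} contains the definitions. The flow with frozen entropy is constructed in Section \ref{f}, the subsolution in Section \ref{s}, and the laminates in Section \ref{l}. The main results are stated in Section \ref{m} and proved in Section \ref{p}. Section \ref{c} discusses their scope.

\section{Weak and entropy solutions}\label{d}

We consider data $(\vr_0,\vu_0,s_0)$ with $\vr_0\ge0$, total mass $M>0$, and total energy $\Ez<\infty$. The first notion is the one used in \cite[Section 3.3]{Fe}.

\begin{Definition}[{\bf Weak solution}]\label{dD1}
A trio $(\vr,\vu,s)$, $\vr\ge0$, is a \emph{weak solution} if \eqref{i1} and \eqref{i3} hold in the weak form incorporating the initial and boundary conditions, and $\int_\Omega E(t,\cdot)\D x=\Ez$ for a.a. $t>0$.
\end{Definition}

Let $\Omega=(0,1)$. The \emph{mass coordinate} $y(t,x)=\int_0^x\vr(t,\cdot)$ carries $\vr\D x$ to the Lebesgue measure on $(0,M)$, and it is injective on a set of full mass. Hence $u$, $p$, $\vt$ may be viewed as functions of $(t,y)$.

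\begin{Definition}[{\bf Entropy solution, $d=1$}]\label{dD2}
A weak solution is an \emph{entropy solution} if $pu\in L^1_{\rm loc}((0,\infty)\times[0,M])$ and
\begin{equation}\label{d1}
\int_0^\infty\!\!\int_0^M\Big[\big(\tfrac12u^2+c_v\vt\big)\partial_t\varphi+pu\,\partial_y\varphi\Big]\D y\D t=0
\quad\mbox{for all }\varphi\in C^1_c((0,\infty)\times[0,M]).
\end{equation}
\end{Definition}

For bounded solutions, \eqref{d1} is equivalent to \eqref{i2}, cf. Wagner \cite{Wa}.

\medskip\noindent{\bf Standing hypotheses.} In Sections \ref{f}--\ref{l} we suppose $\Omega=(0,1)$, $1<\gamma<3$, $s_0\in BV(0,1)$, and put
\[
\theta=\frac{\gamma-1}{2}\in(0,1),\qquad \lambda=\frac{3-\gamma}{2(\gamma-1)}>0,\qquad\mbox{so that}\quad c_v=\tfrac12+\lambda .
\]
Written in the initial mass coordinate, $\exp(s_0/c_v)$ is a function $K\in BV(0,M)$ bounded away from zero. We take $K$ right continuous. By $C(t)$ we denote a generic continuous non--increasing function of $t>0$ determined by the data. \emph{Locally integrable} means integrable on $[t_1,t_2]\times[0,1]$ whenever $0<t_1<t_2<\infty$.

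\section{Flows with frozen entropy}\label{f}

\begin{Proposition}[{\bf Frozen entropy}]\label{fP1}
There is a pair $(\vr,u)$ solving \eqref{i1}, with the initial and boundary conditions, for the pressure $P=K(y)\vr^\gamma$, such that
\begin{equation}\label{f1}
\vr^\theta+|u|\le C(1+1/t).
\end{equation}
Moreover, there is a finite measure $D\ge0$ on $(0,\infty)\times[0,1]$ such that $E=\frac12\vr u^2+c_vP$ satisfies
\begin{equation}\label{f2}
\iint\big[E\partial_t\varphi+(E+P)u\,\partial_x\varphi\big]\D x\D t=\int\varphi\D D\quad\mbox{for all }\varphi\in C^1_c((0,\infty)\times[0,1]),
\end{equation}
and $\int_0^1E(t,\cdot)\D x=\Ez-g(t)$ for a.a. $t$, where $g(t)=D((0,t]\times[0,1])$. If $\vr_0$, $u_0$ are bounded, the term $1/t$ in \eqref{f1} can be omitted.
\end{Proposition}

The proof uses a barrier containing a primitive of the energy. A barrier of this kind was used for isentropic flows by Lu, Sawada and Tsuge \cite{LST}. For bounds on classical non--isentropic solutions see \cite{CYZ}.

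\subsection{A weight}

Extend $\Sigma=K^{1/(2\gamma)}$ to an even, $2M$--periodic function, and let $\Sigma_0=\inf\Sigma>0$. Each point has a punctured neighbourhood on which the variation of $\Sigma$ is small, and each jump has one sign. By compactness there is $\ell\in(0,M)$ such that
\[
\min\{(\D\Sigma)_+(I),(\D\Sigma)_-(I)\}\le\Sigma_0/2\quad\mbox{for all intervals $I$ of length }\ell.
\]
Set
\[
G(y)=\int_{(y-\ell,y]}\Big(1-\frac{y-y'}{\ell}\Big)(\D\Sigma)_+(y'),\qquad \phi(y)=\tfrac12\big(\Sigma(y)+G(y)-G(-y)\big).
\]
Then $G(-y)\le(\D\Sigma)_-([y,y+\ell))\le\Sigma(y)-\Sigma_0/2$ a.e. Denoting by $V$ the variation of $\Sigma$ over a period, we obtain
\begin{equation}\label{f3}
\phi\ge\Sigma_0/4,\qquad\phi(y)+\phi(-y)=\Sigma(y),\qquad\phi'\ge(\Sigma')_+-V/\ell .
\end{equation}
These relations pass to the even mollifications $\phi_n$, $\Sigma_n$ at scale $1/n$. We put $K_n=\Sigma_n^{2\gamma}$.

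\subsection{Approximate solutions}

Extend $\vr$ evenly and $m=\vr u$ oddly to $2$--periodic functions. Choose smooth data with these symmetries, with positive density and mass $M$ on $(0,1)$, such that $(\vr,\sqrt\vr\,u)$ approaches $(\vr_0,\sqrt{\vr_0}\,u_0)$ in $L^\gamma\times L^2$ as $n\to\infty$. For $0\le t\le n$ consider
\begin{equation}\label{f4}
\vr_t+m_x=\ep\vr_{xx}+\sqrt\ep(M-\vr),\qquad m_t+(\vr u^2+P)_x=\ep m_{xx}-\sqrt\ep\,m,\qquad P=K_n(y)\vr^\gamma .
\end{equation}
Here $y_t+m=\ep y_{xx}+\sqrt\ep(Mx-y)$. This semilinear parabolic system has a local smooth solution with $\vr>0$. The solution continues as long as $\vr$ and $u$ stay bounded, because $\vr$ then has a positive lower bound \cite{Ar}.

Put
\[
h=\theta^{-1}\sqrt{\gamma K_n\vr^{\gamma-1}},\qquad w=u+h,\qquad c=\theta h\vr,\qquad\Lambda(t)=\Lambda_0+\frac{1}{a(t+t_n)},
\]
where $\Lambda_0,a,t_n>0$ are fixed below. We work on the maximal time interval on which $|u|+h\le2\Lambda(0)\sup\Sigma$. Constants $C_n$ may depend on $n$ and on this bound, but not on $\ep$. We choose $\ep=\ep_n$ last, so small that $\ep^{1/4}C_n\le 1/n$ for all the constants that occur.

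The energy satisfies $E_t+((E+P)u)_x=\ep E_{xx}-\mathcal D$, where
\[
|\mathcal D-\mathcal D_0|\le\sqrt\ep\,C_n(1+\mathcal D_0),\qquad\mathcal D_0=\ep\big(\vr u_x^2+\gamma K_n\vr^{\gamma-2}\vr_x^2\big).
\]
Hence $\mathcal E(t)=\int_0^1E\D x\le\Ez+o(1)$, and $\int_0^t\int_0^1(|\mathcal D|+\mathcal D_0)\le C$.

\subsection{The uniform bound}

Let $\mathcal L=\partial_t+(u+\theta h)\partial_x-\ep\partial_x^2-2\ep(\vr_x/\vr)\partial_x$. Write $\mathcal R$ for any term with $|\mathcal R|\le C_n(\sqrt\ep+\ep|\vr_x|/\vr)$. Direct computation gives
\begin{gather}
\mathcal Lw=ch\frac{\Sigma_n'}{\Sigma_n}-\ep\theta(\theta+1)h\frac{\vr_x^2}{\vr^2}+\sqrt\ep M\frac{\theta h-u}{\vr}+\mathcal R,\label{f5}\\
\mathcal Lx=u+\theta h+\mathcal R,\qquad\mathcal Ly=c+\mathcal R,\qquad\mathcal L\phi_n(y)=c\phi_n'+\mathcal R,\nonumber\\
\mathcal L\int_0^xE=\theta hE-Pu-\int_0^x\mathcal D+\mathcal R.\nonumber
\end{gather}
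The decisive point is that the energy flux across a characteristic is coercive. Since $\theta<\gamma$,
\[
\theta hE-Pu=\frac c2\Big(u^2-\frac{2\theta}{\gamma}uh+\frac\theta\gamma h^2\Big)\ge c_1\,c\,w^2,\qquad c_1=c_1(\gamma)>0.
\]
With $\kappa=\Sigma_0/8$, define the $2$--periodic barrier
\[
\mathcal B=\Lambda(t)\Big[\phi_n(y)+\kappa\Big(x-\frac yM\Big)\Big]+\frac{A}{\Lambda_0}\Big[\int_0^xE-\frac yM\mathcal E(t)+2\int_0^t\!\!\int_0^1|\mathcal D|\Big]+\frac tn .
\]
For a given $A$ we take $\Lambda_0$ so large that the last two terms are bounded in modulus by $\Sigma_0\Lambda_0/16$. By \eqref{f3},
\begin{equation}\label{f6}
\mathcal B\ge\Sigma_0\Lambda/16,\qquad\mathcal B(t,x)+\mathcal B(t,-x)\le\tfrac98\Lambda\Sigma_n(y).
\end{equation}
Choose $t_n$ so that $w<\mathcal B$ at $t=0$. For bounded data, $t_n$ can be taken independent of $n$.

Suppose $w$ touches $\mathcal B$ for the first time, at a point with $|x|\le1$. Then $\mathcal L(w-\mathcal B)\ge0$ there. As $2h(x)=w(x)+w(-x)$, we have $h\le\Lambda\Sigma_n$. So the first term in \eqref{f5} is at most $c\Lambda(\Sigma_n')_+$. Using \eqref{f3} and $\Lambda'\ge-a\Lambda^2$, we get, for large $\Lambda_0$,
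\[
\mathcal{LB}\ge c\Lambda(\Sigma_n')_+-a\Lambda^2\sup\Sigma+\kappa\Lambda(u+\theta h)+c\Lambda\Big[Ac_1\Big(\frac{\Sigma_0}{16}\Big)^2-\frac V\ell-\frac\kappa M-1\Big]+\frac1n+\mathcal R.
\]
Fix $A$ so that the square bracket exceeds $\kappa/\theta$. Next observe that $u+\theta h+c/\theta\ge w/2$. Indeed either $h\le w/2$, and then $u\ge w/2$; or $h>w/2\ge\Sigma_0\Lambda_0/32$, and then $\vr\ge1$ for large $\Lambda_0$, so that $c/\theta\ge h$. Thus a small $a$, independent of $n$, yields
\[
\mathcal{LB}\ge c\Lambda(\Sigma_n')_++1/n+\mathcal R .
\]

It remains to absorb $\mathcal R$. We may assume $w\ge1$. Distinguishing the cases $h\le1/4$ and $h>1/4$, we find $(\theta h-u)/\vr\le C_n-1/(2\vr)$. Moreover, since $\theta<1$,
\[
\ep C_n|\vr_x|/\vr\le\ep\theta h\vr_x^2/\vr^2+\ep C_n/\vr .
\]
Consequently $\mathcal L(w-\mathcal B)\le\sqrt\ep\,C_n-1/n<0$, a contradiction.

Hence $w<\mathcal B$. By symmetry and \eqref{f6}, $|u|+h\le\frac98\Lambda(t)\sup\Sigma$. The solution therefore exists up to $t=n$ and satisfies \eqref{f1} uniformly in $n$.

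\subsection{The limit}

For smooth $\chi$ consider the weak entropy pair
\[
(\eta,q)=\vr\int_{-1}^1(1,\,u+\theta h\zeta)\,\chi(u+h\zeta)(1-\zeta^2)^\lambda\D\zeta .
\]
We use two facts from \cite{LPS}, valid for constant $K$. First, on bounded sets of $(\vr,u)$, the gradient of $\eta$ in $(\vr,m)$ is bounded, and its Hessian is dominated by a multiple of that of $E$. Second, if a compactly supported probability measure satisfies
\[
\langle\eta_1q_2-\eta_2q_1\rangle=\langle\eta_1\rangle\langle q_2\rangle-\langle\eta_2\rangle\langle q_1\rangle
\]
for all such pairs, then it is a Dirac mass or it is carried by $\{\vr=0\}$.

Multiplying the first equation in \eqref{f4} by $\vr$ gives $\|\ep\vr_x\|_{L^2}\le C_n\ep^{1/4}$. The same bound holds for $\ep m_x$. Thus, along a subsequence, $y^n\to y$ a.e. For $t>0$ we also have
\[
\eta_t+q_x=\ep\eta_{xx}+O\big(C(t)(\mathcal D_0+|K_n'(y^n)|\vr)\big)+o(1)_{L^2},\qquad\ep\eta_x\to0\mbox{ in }L^2 .
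\]
As $\int_0^1|K_n'(y^n)|\vr\D x\le C$, Murat's lemma \cite{Mu} shows that $\eta_t+q_x$ is compact in $H^{-1}_{\rm loc}$.

We have $K_n(y^n)\to K(y)$ wherever $y$ is a continuity point of $K$. The remaining values of $y$ form a countable set. On its preimage $y_x=0$ a.e., so $\vr^n\to0$ in $L^1_{\rm loc}$ there. By the div--curl lemma, the above relation holds for the Young measure at a.a. points, with the constant $K(y(t,x))$. Hence $(\vr^n,m^n)$ converges a.e., along a subsequence. The energy bound controls the fluxes in \eqref{i1} near $t=0$. So we obtain \eqref{i1} and \eqref{f2}, with $D$ the limit of $\mathcal D$.

Finally, $\int P\D x=\int\big|\partial_x\int_0^{y}K^{1/\gamma}\big|^\gamma\D x$. The total energy is therefore weakly lower semicontinuous, and it tends to $\Ez$ as $t\to0$. Proposition \ref{fP1} is proved.

\section{Subsolutions}\label{s}

Let $T^*=\inf\{t>0\,|\,g(t)>0\}$. In this section we suppose $T^*<\infty$.

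\begin{Definition}[{\bf Subsolution}]
A \emph{subsolution} is a field $W=(\vr,m,\Pi,E,Q)$ such that:
\begin{enumerate}
\item $\vr_t+m_x=0$ and $m_t+\Pi_x=0$, with the initial and boundary conditions.
\item $Q$ is locally integrable, $E_t+Q_x=0$ against test functions in $C^1_c((0,\infty)\times[0,1])$, and $\int_0^1E\D x=\Ez$ for a.a. $t$.
\item For $t<T^*$, $W$ consists of the densities and fluxes of the flow of Proposition \ref{fP1}.
\end{enumerate}
We define $p$ and $J$ by $\Pi=m^2/\vr+p$ and $E=\frac12\Pi+\lambda J$.
\end{Definition}

A subsolution has potentials $\psi$ and $Y$, with $\psi_x=y$ and
\[
(\psi_{xx},-\psi_{tx},\psi_{tt})=(\vr,m,\Pi),\qquad(Y_x,-Y_t)=(E,Q).
\]
For an exact solution, $J=p=K\vr^\gamma$. We relax this to
\begin{equation}\label{s1}
K\vr^\gamma<J<K^{1/\gamma}\vr\,p^{1-1/\gamma},
\end{equation}
and we measure the size of a state by
\[
\mathcal N(W)=|Q|+\Pi^5+\Theta^5,\qquad\Theta=\vr\,\frac{p-K\vr^\gamma}{J-K\vr^\gamma}.
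\]

\begin{Proposition}[{\bf Piecewise constant subsolution}]\label{sP1}
There is a continuous non--decreasing function $\kappa_*(t)$, zero for $t\le T^*$ and positive for $t>T^*$, with the following property. Let $0\le\omega\le1$ and $K(t,y)=K(y)e^{\omega\kappa_*(t)}$. Then there is a subsolution such that:
\begin{enumerate}
\item $\vr+|m|\le C(t)$.
\item $W$ is constant on each of countably many disjoint open parallelograms of diameter at most $1$, which cover almost all of $\{t>T^*\}$.
\item On these parallelograms, \eqref{s1} holds with $K=K(t,y(t,x))$.
\item $1_{t>T^*}\,\mathcal N(W)$ is locally integrable.
\end{enumerate}
\end{Proposition}

The proof has three steps. It uses two small, positive, non--decreasing Lipschitz functions $\beta(t)$ and $\ep(t)$. We choose $\beta$ first, and then $\ep$ so that $C(t)\ep\ll\beta$ for the finitely many $C(t)$ below.

\subsection{Storing the lost energy}\label{s41}

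A pressure $2r(t)$ that is constant in space does not affect the motion, and it holds the energy $r(t)$. However, $D$ may be singular in time. Its mass then cannot be spread at once by an integrable flux, so we spread it gradually.

\subsubsection{The extra pressure}

Put $\alpha(\tau)=\min\{1,\tau_+\}^{1/10}$ and $R(t)=\int\alpha(t-t')\D D(z')$, where $z'=(t',x')$. The function $R\le\Ez$ is continuous and non--decreasing, and it is positive exactly for $t>T^*$. For $D$--a.a. $z'$:
\begin{itemize}
\item $1/R\in L^5(t',t'+1)$. This is clear if $t'>T^*$. If $D$ charges $\{t=T^*\}$, use $R(t)\ge g(T^*)\alpha(t-T^*)$.
\item $y(t',\cdot)$ is not constant near $x'$. Otherwise the inequality $|y_t|\le C(t)y_x$ gives vacuum in a neighbourhood of $z'$, and $D$ vanishes there by \eqref{f2}.
\end{itemize}
For such $z'$ and $k\ge1$, choose $0\le f_k\in C_c^\infty(0,M)$ so that $f_k(y(t',\cdot))$ is a probability density supported in $\{|x-x'|\le2^{-k}\}$. Then choose $1\ge\tau_0>\tau_1>\dots\to0$ with
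\begin{equation}\label{s2}
\|f_k\|_{C^2}\,\|1/R\|_{L^5(t',t'+\tau_{k-1})}\le2^{-k}\ep(t').
\end{equation}
We take the $\tau_k$ dyadic and the $f_k$ as multiples of members of a fixed countable family, so the choice is Borel in $z'$. Let $\chi_k$, $k\ge1$, be the piecewise affine hat function with peak $1$ at $\tau_k$ and support $[\tau_{k+1},\tau_{k-1}]$. Put $\chi_0=1-\sum_{k\ge1}\chi_k$.

Given numbers $c_k=c_k(z')\in[\frac12,\frac32]$, define
\[
B(t,y)=\int(1-\alpha(t-t'))\sum_{k\ge1}\chi_k(t-t')\frac{f_k(y)}{c_k}\D D(z'),\qquad\Gamma(t,y)=2\int_0^t(t-\tau)e^{\tau-t}B(\tau,y)\D\tau .
\]
Thus $B\ge0$, $\frac12\Gamma_{tt}=B-\Gamma_t-\frac12\Gamma$, and $\Gamma_y=0$ at $y=0,M$. By \eqref{s2} and the inequalities of Minkowski and H\"older,
\begin{equation}\label{s3}
\big\|\,\|B\|_{C^2}/R\,\big\|_{L^5(T^*,t)}\le C\ep(t),\qquad\|\Gamma(t)\|_{C^2}+\|\Gamma_t(t)\|_{C^2}\le C\ep(t)R(t).
\end{equation}

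We need the normalization
\begin{equation}\label{s4}
c_k=1-\int_0^Mf_k(y)\,\Gamma_{yy}(t',y)\D y .
\end{equation}
Let $\bar\vr(t)=C(t)$ bound the density. Then $\int f_k\D y\le\bar\vr(t')$. Insert a continuous function $\zeta$ in place of $\Gamma_{yy}$ in \eqref{s4}, and compute the resulting $\Gamma_{yy}$. By the estimates giving \eqref{s3}, this map is a contraction on the ball $\sup_t\bar\vr(t)\|\zeta(t)\|_\infty\le\frac12$ if $\ep\bar\vr$ is small. Its fixed point yields \eqref{s4}.

\subsubsection{The displaced flow}

Move each point to $\wt x=x-\Gamma_y(t,y(t,x))$. For $t>0$ this is a locally bi--Lipschitz change of variables that fixes the walls. Its Jacobian is $j=1-\vr\Gamma_{yy}\in[\frac12,\frac32]$. For a function $r(t)$ defined below, set, at the point $(t,\wt x)$,
\[
\wt\vr=\vr/j,\qquad\wt u=u-\Gamma_{ty},\qquad\wt p=P+\Gamma_{tt}+2r,\qquad\wt E=E/j+\tfrac12\Gamma_{tt}+r+\lambda\beta r\wt\vr .
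\]
We have $\D\wt x-\wt u\D t=j(\D x-u\D t)$, and hence $\D y=\wt\vr(\D\wt x-\wt u\D t)$. This is the equation of continuity, with the same mass coordinate.

The momentum equation for $(\vr,u)$ says that $u\D y-P\D t=\D H$ for some $H$. Therefore
\[
\wt u\D y-\wt p\D t=\D\Big(H-\Gamma_t(t,y)-2\int_0^tr\Big),
\]
which is the momentum equation for the new fields. The corrections of the potentials vanish as $t\to0$, so the initial data are unchanged.

\subsubsection{The energy flux}

Let $\wt D$ be the image of $D$ in the new variables. Identity \eqref{f2} extends to Lipschitz test functions. Consequently
\[
Y_1=\int_0^{\wt x}E/j+\wt D\big((0,t)\times[0,\wt x]\big)
\]
has a locally bounded time derivative.

For fixed $z'$, with image $(t',\wt x')$, put
\[
F_0=-1_{\wt x\ge\wt x'},\qquad F_k=F_0+c_k^{-1}\int_0^{\wt x}f_k(y(t,\cdot))\quad(k\ge1).
\]
By \eqref{s4}, at $t=t'$ we have $\|F_k\|_{L^1(0,1)}\le2^{1-k}$ and $F_k|_{\wt x=1}=0$. Also $|\partial_tF_k|\le C(t')\|f_k\|_{C^1}$. By \eqref{s2}, the variation of $F_k$ in time on $(t',t)$ is therefore at most $2^{-k}C(t')\ep(t')\alpha(t-t')$, provided $t-t'\le\tau_{k-1}$.

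It follows that
\[
Z_{z'}=1_{t>t'}\sum_{k\ge0}\chi_k(t-t')\big[(1-\alpha(t-t'))F_k+\alpha(t-t')F_0\big]
\]
is absolutely continuous in $t$ with values in $L^1(0,1)$, with total variation bounded uniformly in $z'$. The same is true of the scalar function $Z_{z'}(t,1)$, and $Z_{z'}(t,1)\le-\frac{9}{10}\alpha(t-t')$. Hence
\[
Z=\int Z_{z'}\D D=\int_0^{\wt x}B-\wt D\big((0,t)\times[0,\wt x]\big)
\]
satisfies $Z_t\in L^1$, and $Z(\cdot,1)$ is absolutely continuous with $\frac9{10}R\le-Z(t,1)\le\Ez$.

Now define
\[
r(t)=\frac{1}{1+\lambda\beta M}\Big(-Z(t,1)+\int_0^1(\Gamma_t+\tfrac12\Gamma)\D\wt x\Big).
\]
It is locally absolutely continuous, with $R/2\le r\le2\Ez$. The function
\[
Y=\int_0^{\wt x}\wt E=Y_1+Z-\int_0^{\wt x}(\Gamma_t+\tfrac12\Gamma)+r(\wt x+\lambda\beta y)
\]
has a locally integrable time derivative, and $Y(t,1)=\Ez$. With $\wt Q=-Y_t$ we have obtained a subsolution.

Since $2c_v=1+2\lambda$, we compute
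\[
2\lambda\wt J=2\lambda P/j+2\lambda\beta r\wt\vr+\wt\vr\,\big(u^2-\wt u^2+P\Gamma_{yy}\big),\qquad P/j=K\wt\vr^\gamma j^{\gamma-1}.
\]
From now on we drop the tildes. By \eqref{s3}, $\vr+|u|\le C(t)$, and for $t>T^*$
\begin{equation}\label{s5}
J=K\vr^\gamma+\vr\big(\beta r+O(C(t)\ep r)\big),\qquad p=K\vr^\gamma+2B+2r+O(C(t)\ep r).
\end{equation}
In particular $\Pi\in L^5_{\rm loc}$ and $\psi\in C^1$ for $t>0$.

\subsection{Filling the vacuum}

Condition \eqref{s1} requires $\vr>0$. To achieve this we must move mass, without letting it cross a large jump of $K$.

Call a rectangle $\mathcal T\times(a,b)$, with $\mathcal T$ open and compactly contained in $(T^*,\infty)$, \emph{good} if for each $t\in\mathcal T$ the open interval $(y(t,a),y(t,b))$ is non--empty and the oscillation of $K$ on it is less than $\ep r(t)$.

Almost every point $(t_0,x_0)$ with $t_0>T^*$ lies in a good rectangle. To see this, let $[x_-,x_+]$ be the level interval of $y(t_0,\cdot)$ containing $x_0$, and let $y_0$ be the level.
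\begin{itemize}
\item If $y_0\in(0,M)$ is a continuity point of $K$, take $a<x_-$ and $b>x_+$ close to these endpoints.
\item Only countably many other levels remain, so we may assume $x_-<x_0<x_+$. If $y_0>0$, take $b\in(x_0,x_+)$ and $a<x_-$ close to $x_-$. Then $y(t,b)=y_0$ for $t$ near $t_0$, and $K$ has a left limit at $y_0$. The case $y_0=0$ is symmetric.
\end{itemize}

In a good rectangle choose $\chi\in C_c^\infty(a,b)$, $0\le\chi\le1$, with $\int\chi\vr(t_0,\cdot)>0$. Choose $b_0,b_1$ so that $\vr_*=1_{(a,b)}(x-a)^2(b-x)^2e^{b_0+b_1x}$ has the same mass and first moment as $\chi\vr(t_0,\cdot)$. Then
\[
\zeta(x)=\chi\psi(t_0,x)+\int_a^x(x-x')\big(\vr_*-\chi\vr(t_0,\cdot)\big)(x')\D x'
\]
is of class $C^2$ and is supported in $[a,b]$. Shrinking $\mathcal T=(t_1,t_2)$ around $t_0$, we have $\zeta''-2\chi'y-\chi''\psi\ge\vr_*/2$ for $t\in\mathcal T$.

Let $\eta(t)\le1$ be a positive multiple of $((t-t_1)(t_2-t))_+^4$. The potential $\eta(\zeta-\chi\psi)$ generates a perturbation
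\[
-\eta\chi\,(\vr,m,\Pi)+(\hat\vr,\hat m,\hat\Pi),
\]
where
\[
\hat\vr=\eta(\zeta''-2\chi'y-\chi''\psi),\qquad\hat m=\eta\chi'\psi_t-\eta'(\zeta-\chi\psi)_x,\qquad\hat\Pi=\eta''(\zeta-\chi\psi)-2\eta'\chi\psi_t .
\]
These three functions are bounded. So is $\hat m^2/\hat\vr$, because $\eta'^2\le C\eta$ and $\zeta'^2\le C\vr_*$.

We perturb the energy by $-\eta\chi E+\frac12\hat\Pi+\lambda\beta r\hat\vr$. First, however, we add to $\hat\Pi$ the bounded function of $t$ that makes this expression have zero mean in $x$. The primitive in $x$ of the energy perturbation has an integrable time derivative, and this defines the perturbation of $Q$.

Take countably many such rectangles whose union $\mathcal O$ has full measure in $\{t>T^*\}$, and add all the perturbations with small positive weights. The sum of the weights is less than $\frac12$, and the series converge in $L^1$. We obtain a subsolution $W'$ with
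\[
(\vr',m',\Pi')=(1-\varsigma)(\vr,m,\Pi)+(\hat\vr,\hat m,\hat\Pi),\qquad J'=(1-\varsigma)J+\beta r\hat\vr,
\]
where the hats now denote the sums. For small enough weights,
\[
\varsigma+\hat\vr+\hat\vr^{\,\gamma-1}+|\hat m|+|\hat\Pi|+\hat m^2/\hat\vr\le\ep r .
\]
The density $\vr'$ is locally bounded away from zero on $\mathcal O$.

Each single perturbation, taken with weight one, keeps $y$ monotone in $x$ and leaves $y(t,a)$, $y(t,b)$ unchanged. Thus, at a.a. points with $\vr>0$, either $y'=y$, or $y'$ and $y$ lie in a common interval $(y(t,a),y(t,b))$. Hence $|K(y')-K(y)|\le\ep r$ at such points. Furthermore,
\[
(1-\varsigma)\vr u^2+2u\hat m-u^2\hat\vr\le m'^2/\vr'\le(1-\varsigma)\vr u^2+\hat m^2/\hat\vr .
\]
Consequently \eqref{s5} holds for $W'$, with $(1-\varsigma)B$ in place of $B$. It remains true if $K(y')$ is replaced by $K(t,y')$, where we set $\kappa_*=\ep R$. Dropping the primes, we arrive at
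\begin{equation}\label{s6}
\tfrac12\beta r\le J/\vr-K\vr^{\gamma-1}\le\tfrac32\beta r,\qquad r\le p-K\vr^\gamma\le3r+2B .
\end{equation}

The lower bound on $p$ implies $K^{1/\gamma}p^{1-1/\gamma}\ge K\vr^{\gamma-1}+r/C(t)$, with $C(t)$ independent of $\beta$ and $\ep$. We fix $\beta\le1/(3C(t))$. Then $W$ is \emph{strict} on $\mathcal O$ in the following sense: locally in $\mathcal O$, the functions $\vr$, $1/\vr$, $m$, $J$ are bounded, and both inequalities \eqref{s1} hold a.e. with a fixed positive margin. By \eqref{s3} and \eqref{s6}, $\mathcal N(W)$ is locally integrable, also up to $t=T^*$ if $T^*>0$.

\subsection{Removing the roughness}

The upper bound in \eqref{s1} is not a convex condition, so mollification is not available. Instead we cut the subsolution off along thin strips of high pressure.

\begin{Lemma}\label{sL1}
Let $W$ be strict on an open set, with $\mathcal N(W)\in L^1_{\rm loc}$ there, and let $\delta>0$. Almost every point $z_0$ of this set is the centre of arbitrarily small parallelograms $\Delta'$, of a shape depending only on $z_0$ and $\delta$, with the following property. The potentials can be changed in a compact subset of $\Delta'$ so that the new subsolution $W'$ is strict on $\Delta'$, is constant on a concentric parallelogram of area at least $|\Delta'|/5$, and satisfies
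\[
\int_{\Delta'}\big(|W'-W|+|\mathcal N(W')-\mathcal N(W)|\big)\le\delta|\Delta'|,\qquad\sup_{\Delta'}(\vr'+|m'|)\le\sup_{\Delta'}(\vr+|m|)+\delta .
\]
\end{Lemma}

\begin{proof}
Let $z_0$ be a Lebesgue point of $(\vr,m,\Pi,E)$ in $L^5$ and of $Q$ in $L^1$, with value $W_0$. Since $\vr>0$, we may assume that $K(t,y)$ is continuous at the corresponding point.

Blow up at $z_0$ at scale $\ell$. There are a quadratic $\psi_0$ and an affine $Y_0$, both generating $W_0$, such that $\psi-\psi_0\to0$ in $W^{2,5}_{\rm loc}\subset C^1$ and $Y-Y_0\to0$ in $W^{1,1}_{\rm loc}$ as $\ell\to0$. The second convergence is also locally uniform. Indeed it is uniform along finitely many suitably chosen lines $x={\rm const}$, as closely spaced as we wish, and $Y$ is monotone in $x$.

In the rescaled variables put $\Delta=\{|t|+|x|/L<1\}$, $\Delta'=2\Delta$, and $\tau_\pm=t\pm x/L$. Let $b(0)=b'(0)=0$ and $b''(\tau)=1_{\{1-\nu<|\tau|<1\}}$. Take cut--off functions with values in $[0,1]$: $\chi_1\in C_c^\infty(\Delta)$, equal to $1$ on $(1-\nu)\Delta$, and $\chi_2\in C_c^\infty(2\Delta)$, equal to $1$ on $\Delta$. Define
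\begin{align*}
\psi'&=\psi+\chi_1(\psi_0-\psi)+A\chi_2\big[b(\tau_+)+b(\tau_-)\big],\\
Y'&=Y+\chi_1(Y_0-Y)+\tfrac12AL\chi_2\big[b'(\tau_+)-b'(\tau_-)\big].
\end{align*}
Let $\overline W=\chi_1W_0+(1-\chi_1)W$ and $a=A\chi_2[b''(\tau_+)+b''(\tau_-)]\in[0,2A]$. Up to errors that are uniformly small when first $\nu$ and then $\ell$ is small,
\[
\vr'=\overline\vr+a/L^2,\qquad m'=\overline m+O(a/L),\qquad\Pi'=\overline\Pi+a,\qquad J'=\overline J,\qquad Q'=\overline Q+O(aL).
\]
Also $K$ is uniformly close to its value at $z_0$.

We choose $A$ large, then $L$ large, then $\nu$ small, and finally $\ell$ small. The lower bound in \eqref{s1} keeps a margin, by convexity. Where $\chi_1\in\{0,1\}$, the upper bound keeps a margin as well, because increasing $\Pi$ only improves it. Where $0<\chi_1<1$, we have $a\ge A$ and $p'\ge A-C$, so the upper bound holds for large $A$.

On $(1-\nu)\Delta$ we have $W'=W_0$. The function $a$ is supported in a set of measure $O(\nu)$. Hence $W'$ and $W$ are both close to $W_0$, in $L^5$ for the first four components and in $L^1$ for $Q$. On the range of $W$ and $W'$, the function $\mathcal N$ is continuous and bounded by $C(1+\Pi^5+|Q|)$. The estimates follow.
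\end{proof}

By Vitali's theorem, almost all of $\mathcal O$ is covered by disjoint parallelograms $\Delta'$ as in Lemma \ref{sL1}. We modify $W$ in each of them. We then repeat the procedure in the parts of the $\Delta'$ lying outside the closed inner parallelograms, using $\delta=2^{-n}$ at the $n$--th step. The parallelograms at that step are taken so small that the current bound $C(t)$ for $\vr+|m|$ varies by at most $2^{-n}$ on each of them.

At each step the area of the remaining set is reduced by the factor $4/5$. The sequence converges in $L^1_{\rm loc}([0,\infty)\times[0,1])$ for the first four components, and in $L^1$ away from $t=0$ for $Q$. The limit has all the properties listed in Proposition \ref{sP1}.

\section{Laminates}\label{l}

We now pass to the Lagrangian state $\vw=(v,u,p,\se,F)$, with the $\ell^1$ norm. Its components are the specific volume, the velocity, the pressure, the specific total energy and the energy flux. They are subject to
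\begin{equation}\label{l1}
v_t=u_y,\qquad u_t+p_y=0,\qquad\se_t+F_y=0 .
\end{equation}
Define $\vt$ and $q$ by
\[
\se=\tfrac12(u^2+pv)+\lambda\vt,\qquad q=F-pu .
\]
A state is physical if $p=Kv^{-\gamma}$, $\vt=pv$ and $q=0$. With $v=1/\vr$ and $\vt=J/\vr$, condition \eqref{s1} defines the open set
\[
\HH_K=\big\{\vw\ \big|\ v,p>0,\ \ Kv^{1-\gamma}<\vt<K^{1/\gamma}p^{1-1/\gamma}\big\}.
\]

A \emph{wave line} of speed $\sigma$ is a line with direction $(1,-\sigma,-\sigma^2,b,\sigma b)$, where $b\in R$ is arbitrary. Along such a line $u^2+pv$ is affine. Hence $\vt$ is affine too, with a slope that is at our disposal. The inequalities defining $\HH_K$ are convex in $(v,p,\vt)$. So a wave segment with endpoints in $\HH_K$ lies in $\HH_K$.

A \emph{laminate} in $\HH_K$ is a probability measure obtained from a Dirac mass by finitely many splittings of an atom into the endpoints of such a segment, preserving the barycentre, cf. \cite{MS}.

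\subsection{The chord through a state}

\begin{Lemma}\label{lL1}
Each $\vw\in\HH_K$ lies inside a unique wave segment $[\vw_A,\vw_B]$ of positive speed $\sigma$ whose endpoints satisfy $p=Kv^{-\gamma}$ and $\vt=pv$. This \emph{chord} depends continuously on $(\vw,K)$, and
\begin{equation}\label{l2}
\sigma^2\le\gamma K\Theta^{\gamma+1},\qquad\Theta=\frac{p-Kv^{-\gamma}}{\vt-Kv^{1-\gamma}} .
\end{equation}
Given $v$ and $p>Kv^{-\gamma}$, every speed $\sigma>0$ occurs for a suitable $\vt$.
\end{Lemma}

\begin{proof}
Let $P(v)=Kv^{-\gamma}$. The line of slope $-\sigma^2$ through $(v,p)$ meets the graph of $P$ at two points $v_A<v<v_B$. Let $\langle\cdot\rangle$ denote the two--point average with barycentre $v$, and put $\vt(\sigma)=\langle v'P(v')\rangle$. We have to solve $\vt(\sigma)=\vt$.

First, $\vt(\sigma)-v_Ap=(v-v_A)P(v_B)\le(v-v_A)P(v)$. Together with Jensen's inequality, this gives
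\begin{equation}\label{l3}
0<\vt(\sigma)-vP(v)\le v_A\,(p-P(v)).
\end{equation}
Since $\sigma^2\le|P'(v_A)|$, we get $\vt(\sigma)\to Kv^{1-\gamma}$ as $\sigma\to\infty$. As $\sigma\to0$, we have $v_A\to P^{-1}(p)$ and $v_B\to\infty$, so that $\vt(\sigma)\to K^{1/\gamma}p^{1-1/\gamma}$.

Next, $\vt(\cdot)$ is injective. Otherwise a non--zero measure supported in four points would annihilate $1$, $v$, $v^{1-\gamma}$, $v^{-\gamma}$, whereas the generalized Vandermonde determinant does not vanish. Thus $\vt(\cdot)$ is a monotone bijection onto the interval defining $\HH_K$. This gives existence, uniqueness and continuity. Finally, \eqref{l3} yields $v_A\ge1/\Theta$, and \eqref{l2} follows.
\end{proof}

The endpoints of the chord are physical except for the flux defect $q$. Averaging over the two endpoints, we define the continuous function
\[
\Phi(\vw,K)=\big\langle\,|\vw'-\vw|+|q'|\,\big\rangle .
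\]
We have $\langle|v'-v|\rangle\le2v$, $\langle|p'-p|\rangle\le2\min\{p,\sigma^2v\}$ and $\langle|\se'-\se|\rangle\le2\se$. Moreover,
\[
q'-q=(F'-F)-u(p'-p)-p'(u'-u),\qquad\langle p'|u'-u|\rangle\le\sigma(\vt+pv)\le C\sigma\se .
\]
Consequently,
\begin{equation}\label{l4}
\Phi\le|q|+2|u|\min\{p,\sigma^2v\}+C(1+\sigma)^2(v+\se).
\end{equation}

\subsection{Carrying the energy flux}

The flux defect is removed by giving a very large velocity to a very small fraction of the gas. The use of rare states of large amplitude is in the spirit of the staircase laminates of Faraco \cite{Fa}.

\begin{Lemma}\label{lL2}
For any $\vw\in\HH_K$ and $\delta>0$ there is a laminate $\mathcal V$ in $\HH_K$, with barycentre $\vw$, such that
\[
\int|\vw'-\vw|\D\mathcal V\le2\Phi(\vw,K)+\delta,\qquad\int\Phi(\vw',K)\D\mathcal V\le\delta .
\]
\end{Lemma}

\begin{proof}
Let $\mathbf f=(0,0,0,0,1)$. Split $\vw$ along its chord into two interior points close to $\vw_A$ and $\vw_B$. These have the same chord as $\vw$. Let $\bar\vw$ be one of them, and let $q_0$ be the value of $q$ at the nearby endpoint. Then $\Phi(\bar\vw-q_0\mathbf f,K)$ is as small as we wish. If $q_0=0$, we leave $\bar\vw$ unchanged.

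Otherwise write $\bar\vw=(v,u,p,\se,F)$, and let $|\sigma|\to\infty$ with $\sigma q_0>0$. On a wave line of speed $\sigma$ through $\bar\vw$, take the point $\vw_2$ with
\[
v_2=v/2,\qquad u_2=u+\sigma v/2,\qquad p_2=p+\sigma^2v/2 .
\]
By Lemma \ref{lL1} we can choose $\vt_2$ so that $\vw_2\in\HH_K$ and the chord of $\vw_2$ has speed $1$. Then $\vt_2<K^{1/\gamma}p_2^{1-1/\gamma}=o(\sigma^2)$, and therefore
\[
\se_2=\tfrac14\sigma^2v^2+o(\sigma^2),\qquad F_2=F+\sigma(\se_2-\se)=\tfrac14\sigma^3v^2+o(|\sigma|^3).
\]
Since $p_2u_2=\frac14\sigma^3v^2+O(\sigma^2)$, the leading terms in $q_2$ cancel. By \eqref{l4}, $\Phi(\vw_2,K)=o(|\sigma|^3)$.

Give $\vw_2$ the weight $\mu=4q_0/(\sigma^3v^2)$, and give the weight $1-\mu$ to
\[
\vw_1=\bar\vw-\frac{\mu}{1-\mu}(\vw_2-\bar\vw).
\]
As $|\sigma|\to\infty$, we have $\vw_1\to\bar\vw-q_0\mathbf f\in\HH_K$ and $\mu\,\Phi(\vw_2,K)\to0$. The mean displacement in this splitting tends to $2|q_0|$. This proves both estimates.
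\end{proof}

\subsection{Convex integration}

Call a perturbation \emph{admissible} in an open set $\mathcal G$ if it has the form
\[
(\phi_{yy},\,\phi_{ty},\,-\phi_{tt},\,Z_y,\,-Z_t),\qquad\phi,Z\in C_c^\infty(\mathcal G).
\]
It then solves \eqref{l1}.

\begin{Proposition}\label{lP1}
Let $\mathcal G$ be a bounded open set, and let $K(t,y)$ be positive and continuous at a.a. points of $\mathcal G$. Let $\vw_0$ be a constant state with $\vw_0\in\HH_{K}$ a.e. in $\mathcal G$ and $\Phi(\vw_0,K)\in L^1(\mathcal G)$. Then there are admissible perturbations $\vw_n$ of $\vw_0$, with $\vw_n\in\HH_K$ a.e., which converge in $L^1(\mathcal G)$ to a field $\vw$ that is physical a.e. and satisfies
\[
\|\vw-\vw_0\|_{L^1(\mathcal G)}\le2\int_{\mathcal G}\Phi(\vw_0,K)+|\mathcal G| .
\]
\end{Proposition}

\begin{proof}
A single splitting is realized on a square by
\[
\phi=\chi N^{-2}h(N(y-\sigma t)),\qquad Z=b\chi N^{-1}h'(N(y-\sigma t)),
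\]
where $N$ is large, $\chi$ is a cut--off function, and $h$ is smooth and periodic. The function $h''$ takes values between the two required amplitudes, and it equals them on most of the period. The perturbed state stays arbitrarily close to the segment. It coincides with the endpoints on open sets of almost the correct measure, where the construction can be repeated. In this way any laminate is realized up to an arbitrarily small error in distribution, with values in a fixed compact subset of $\HH_K$.

Suppose $\vw_n$ is given, with $\Phi(\vw_n,K)\in L^1(\mathcal G)$. Let $z_0$ be a continuity point of $K$ with $\vw_n(z_0)\in\HH_{K(z_0)}$. Apply Lemma \ref{lL2} at $z_0$, and rescale the corresponding perturbation to a square centred at $z_0$. By continuity, for every sufficiently small square the perturbed state lies in $\HH_{K(z)}$ at each point $z$ of the square. The two estimates of Lemma \ref{lL2} hold for the averages over the square, with $2\delta$ in place of $\delta$.

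By Vitali's theorem, finitely many disjoint squares of this kind carry all but an arbitrarily small part of $\int\Phi(\vw_n,K)$. We obtain $\vw_{n+1}$ with
\[
\int_{\mathcal G}\Phi(\vw_{n+1},K)\le2^{-n-3}|\mathcal G|,\qquad\|\vw_{n+1}-\vw_n\|_{L^1}\le2\int_{\mathcal G}\Phi(\vw_n,K)+2^{-n-2}|\mathcal G| .
\]
Hence $\vw_n\to\vw$ and $\Phi(\vw_n,K)\to0$, both in $L^1$ and a.e. At a point of convergence, the heavier endpoint of the chord of $\vw_n$ also tends to $\vw$, and its flux defect tends to zero. Thus $pv^\gamma=K$, $\vt=pv$ and $q=0$ a.e.
\end{proof}

\section{The main results}\label{m}

\begin{Theorem}[{\bf Existence for $d=1$}]\label{mT1}
Let $\Omega=(0,1)$ and $1<\gamma<3$. Let
\[
\vr_0\ge0,\qquad\vr_0\not\equiv0,\qquad\vr_0\in L^\gamma(0,1),\qquad\vr_0u_0^2\in L^1(0,1),\qquad s_0\in BV(0,1).
\]
Then the Euler system has a global entropy solution in the sense of Definition \ref{dD2}. Its entropy is non--decreasing along every particle path, and its energy density converges weakly to the initial one as $t\to0$.

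Moreover, there is $T^*\in[0,\infty]$ such that:
\begin{enumerate}
\item For $0<t<T^*$, the solution obeys the bound \eqref{f1} and satisfies \eqref{i2}.
\item If $T^*<\infty$, there is a continuum of such solutions. They coincide for $t<T^*$. For $t>T^*$ they are free of vacuum and have pairwise different total entropies.
\end{enumerate}
If $\vr_0$ and $u_0$ are bounded, then $pu$ is integrable in $(t,y)$ up to $t=0$.
\end{Theorem}

In higher dimensions, large velocities need not decay as they do in \eqref{f1}. This leads to a negative result.

\begin{Theorem}[{\bf Non--existence for $d=2,3$}]\label{mT2}
Let $\Omega$ be the unit ball in $R^d$, $d=2,3$, and let $\gamma>1$. There are data with $\vt_0=1$, with $\vr_0$ positive and continuous on $\overline\Omega$, $s_0\in BV(\Omega)$, and $\vu_0\in L^q(\Omega)$ for all $q<3$, such that:
\begin{enumerate}
\item On any time interval $(0,T)$, there is exactly one weak solution in the sense of Definition \ref{dD1}.
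\item Its energy flux $(E+p)\vu$ is not locally integrable in $(t_1,t_2)\times\Omega$, for any $0\le t_1<t_2\le T$.
\end{enumerate}
In particular, no weak solution with these data satisfies \eqref{i2} in the sense of distributions on any time interval.
\end{Theorem}

\section{Proof of the main results}\label{p}

\subsection{Proof of Theorem \ref{mT1}}

If $T^*=\infty$, the flow of Proposition \ref{fP1}, with $s=c_v\log K(y)$, is the desired solution. The verification is the same as the one below, with no perturbation. Suppose $T^*<\infty$. Fix $\omega\in[0,1]$, and take the subsolution of Proposition \ref{sP1}. Put $s(t,y)=c_v\log K(t,y)$.

\begin{enumerate}
\item {\bf The subsolution in the mass coordinate.} Set
\[
\vw_0=(1/\vr,\ m/\vr,\ p,\ E/\vr,\ Q-mE/\vr).
\]
The function $y$ is locally Lipschitz for $t>0$, with $y_x=\vr$ and $y_t=-m$. Using $\varphi(t,y(t,x))$ as a test function, we obtain $\se_t+F_y=0$ against test functions in $C^1_c((0,\infty)\times[0,M])$. Vacuum occurs only for $t<T^*$, and all fluxes vanish on it.

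The parallelograms are mapped onto disjoint parallelograms $\mathcal G_i$, which cover almost all of $(T^*,\infty)\times(0,M)$. On each of them $\vw_0$ is constant and belongs to $\HH_K$. By \eqref{s1} we have $J<p$, so $E\le C\Pi$. As $\gamma+1<4$, estimates \eqref{l2} and \eqref{l4} give
\[
\vr\,\Phi(\vw_0,K)\le|\vr Q-mE|+3p|m|+C(1+\Theta^4)(1+E)\le C(t)\big(1+\mathcal N(W)\big).
\]
Since $\D y=\vr\D x$, the function $\Phi(\vw_0,K)$ is locally integrable in $(t,y)$.

\item {\bf The energy balance.} Apply Proposition \ref{lP1} in each $\mathcal G_i$. Let $\vw^n$ be the field equal to the $n$--th iterate on $\mathcal G_1,\dots,\mathcal G_n$ and to $\vw_0$ elsewhere. Then $\vw^n\to\vw$ in $L^1_{\rm loc}((0,\infty)\times[0,M])$, and $\vw$ is physical a.e.

Admissible perturbations preserve the equation $\se_t+F_y=0$. They also preserve $\int\se\D y=\Ez$ and, for $t>T^*$, $\int v\D y=1$. In the limit we obtain \eqref{d1} and the conservation of total energy.

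\item {\bf Return to the Eulerian variables.} For $t<T^*$, let $X^n=X$ be the generalized inverse of $y(t,\cdot)$. For $t>T^*$, put $X^n(t,y)=\int_0^yv^n$ and $X(t,y)=\int_0^yv$. As $v>0$ a.e., $X(t,\cdot)$ is an absolutely continuous homeomorphism onto $[0,1]$ with an absolutely continuous inverse. We define $\vr=1/v$, $u$ and $s$ at the point $x=X(t,y)$. Then $y$ is the mass coordinate of $\vr$.

Let $\varphi=\varphi(t,x)$ be a test function and $f$ a bounded Borel function. For the subsolution we have
\begin{align}
\iint f(y)\,(\varphi_t+u\varphi_x)(t,X)\D y\D t&=-\int_0^1\vr_0f(y(0,x))\varphi(0,x)\D x,\label{p1}\\
\iint\big[u\,\varphi_t(t,X)+(u^2+pv)\varphi_x(t,X)\big]\D y\D t&=-\int_0^1\vr_0u_0\varphi(0,x)\D x,\label{p2}
\end{align}
where $\varphi$ vanishes at the walls in \eqref{p2}.

In each $\mathcal G_i$ the fields $\vw^n$ and $X^n$ are smooth, with $X^n_t=u^n$ and $X^n_y=v^n$. There the integrands in \eqref{p1} and \eqref{p2} are the divergences
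\[
\partial_t\big(f\,\varphi(t,X^n)\big)\qquad\mbox{and}\qquad\partial_t\big(u^n\varphi(t,X^n)\big)+\partial_y\big(p^n\varphi(t,X^n)\big).
\]
Compactly supported perturbations do not change their integrals. So \eqref{p1} and \eqref{p2} hold for $\vw^n$.

Since $\lambda\vt^n\ge0$, we have $(u^n)^2+p^nv^n\le2\se^n$. These functions are therefore locally equi--integrable for $t>0$, and they are bounded in $L^\infty_tL^1_y$. Hence \eqref{p1} and \eqref{p2} pass to the limit.

Identity \eqref{p2}, together with \eqref{p1} for $f=1$, is \eqref{i1}. Identity \eqref{p1} for $f=c_v\log K(y)$, combined with the monotonicity of $\kappa_*$, gives \eqref{i3}.

\item {\bf The remaining claims.} The total entropy equals $\int\vr_0s_0\D x+\omega c_vM\kappa_*(t)$, which separates the solutions for $t>T^*$. As $t\to0$, the triple $(\vr,\vr u,\vr s)$ converges weakly to the data. The energy is convex in these variables, so it is lower semicontinuous on every subinterval. Its total is $\Ez$. Hence the energy density converges weakly, as a measure, to the initial one.

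For bounded data, $C(t)$, $\beta$ and $\ep$ can be taken constant. All the integrability statements then hold up to $t=0$.
\end{enumerate}
Theorem \ref{mT1} is proved.

\subsection{Proof of Theorem \ref{mT2}}

We superpose steady rotating rings whose energies decrease so fast that the relative energy inequality \cite{Da} applies to each partial sum. A related use of weak--strong stability, for generic incompressible data, appears in Galeati \cite{Ga}.

\begin{enumerate}
\item {\bf The data.} Let $r=|(x_1,x_2)|$, and let $\mathbf e$ be the unit angular vector field. For large $H_k$, choose a smooth function $0\le U_k(r)\le H_k$ with $\int U_k^3\D r\ge1$, supported in a subinterval of $(\frac14+2^{-k-2},\frac14+2^{-k-1})$ of length $2H_k^{-3}$. Put
\[
\vu_n=\sum_{k\le n}U_k(r)\,\mathbf e,\qquad\log\vr_n=\int_0^r\frac{|\vu_n|^2}{r'}\D r',\qquad L_n=\|\Grad\vu_n\|_{L^\infty}.
\]
The field $\vu_n$ is tangent to $\partial\Omega$, and
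\[
\Div\vu_n=0,\qquad\vu_n\cdot\Grad\vr_n=0,\qquad\vu_n\cdot\Grad\vu_n=-\Grad\log\vr_n .
\]
So $(\vr_n,\vu_n)$ is a smooth steady solution with $\vt=1$. We choose the heights inductively, with $H_{n+1}\ge2H_n+n\,e^{nL_n}$.

Let $(\vr_0,\vu_0)$ be the limit as $n\to\infty$, and let $\vt_0=1$, that is, $s_0=-\log\vr_0$. These data have the stated regularity, and they form a steady weak solution. Moreover,
\[
\|\vu_0-\vu_n\|_{L^2}^2+\|\log(\vr_0/\vr_n)\|_{L^\infty}\le C/H_{n+1}.
\]

\item {\bf Uniqueness.} For any weak solution with these data, consider the relative energy
\[
\mathcal E_n(t)=\int_\Omega\Big[\tfrac12\vr|\vu-\vu_n|^2+c_v\vr(\vt-1-\log\vt)+\vr\log\frac{\vr}{\vr_n}-\vr+\vr_n\Big]\D x .
\]
Up to an additive constant, it equals
\[
\int_\Omega\Big[E-\vr s-\vr\vu\cdot\vu_n+\vr\big(\tfrac12|\vu_n|^2-\log\vr_n\big)\Big]\D x .
\]
The total energy is constant, and the total entropy is not smaller than its initial value. Test the momentum equation by $\vu_n$, and the equation of continuity by $\frac12|\vu_n|^2-\log\vr_n$. The pressure drops out, and we obtain
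\[
\mathcal E_n(t)\le\mathcal E_n(0)-\int_0^t\!\!\int_\Omega\vr(\vu-\vu_n)\otimes(\vu-\vu_n):\Grad\vu_n\le\mathcal E_n(0)+2L_n\int_0^t\mathcal E_n .
\]
By Gronwall's lemma, $\mathcal E_n(t)\le Ce^{2L_nt}/H_{n+1}\to0$ for a.a. $t$. Fatou's lemma then yields $\vr=\vr_0$, $\vu=\vu_0$, $\vt=1$.

\item {\bf The flux.} We have $(E+p)|\vu|\ge\frac12|\vu_0|^3$, and $\sum_k\int U_k^3\D r=\infty$. So the flux is not integrable near any interior point of $\{r=\frac14\}$, on any time interval.
\end{enumerate}
Theorem \ref{mT2} is proved.

\section{Conclusion}\label{c}

In one space dimension, large data entropy solutions exist globally as soon as the energy is finite and the entropy has bounded variation. For such data, measure--valued solutions are not needed for existence. In two and three dimensions, the existence problem for \eqref{i1}--\eqref{i3} in the finite energy class has a negative answer. Consequently, no selection criterion can produce statistical solutions that are supported on distributional solutions of \eqref{i1}--\eqref{i3} for all initial laws. The relaxation of \eqref{i2} to a total energy balance, as in \cite{Fe}, cannot simply be undone.

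The scope of these results has the following limits.
\begin{itemize}
\item After $T^*$, the solutions of Theorem \ref{mT1} are not unique, and we have no $L^\infty$ bound for them. Their entropy production is not tied to shocks. We do not claim that they are vanishing viscosity limits.
\item After $T^*$, we prove the energy balance in the form \eqref{d1}. We do not prove that the Eulerian flux $\vr u^3$ is integrable there. Theorem \ref{mT2} concerns the Eulerian form \eqref{i2}, and its obstruction is precisely the failure of this integrability.
\item The bounded variation of $s_0$ is essential to our proof of Proposition \ref{fP1}. We do not know whether Theorem \ref{mT1} holds for merely bounded entropy.
\end{itemize}

\end{document}
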